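\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.75cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{assum}[thmx]{Assumption}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\pa}{\partial}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\Fl}{\operatorname{Fl}}
\numberwithin{equation}{section}
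\allowdisplaybreaks

\begin{document}
\title[Nonexistence of type II blow-up]{Nonexistence of type II blow-up for the energy-critical wave equation with nonnegative free evolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the focusing wave equation $\pa_t^2u-\Delta u=u^5$ in three space dimensions, for finite energy data whose free evolution is nonnegative. This class contains all data $(0,u_1)$ with $u_1\ge0$. We prove that such a solution cannot blow up in finite time while its energy norm stays bounded. We also prove that a bounded solution does not concentrate in infinite time. There is no assumption on the symmetry, size or smoothness of the data, or on the number of bubbles. By the constructions of Krieger, Schlag and Tataru (2009) and of Donninger and Krieger (2013), both statements fail without the sign condition.
\end{abstract}

\maketitle

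\section{Introduction}
\subsection{Motivations}
We study the focusing energy-critical wave equation
\begin{equation}\label{eq:nlw}
\Box u:=\pa_t^2u-\Delta u=u^5,\qquad \vec u(0)=(u_0,u_1)\in\cH:=\dot H^1(\R^3)\times L^2(\R^3),
\end{equation}
where $\vec u=(u,\pa_tu)$. It has a unique maximal solution with $\vec u\in C([0,T_+);\cH)$ and $u\in L^5_{\rm loc}([0,T_+);L^{10})$. The energy $E(u)=\frac12\|\vec u\|_\cH^2-\frac16\int u^6$ is conserved; see \cite{KM}.

A finite time blow-up is of \emph{type II} if $\|\vec u(t)\|_\cH$ stays bounded. Such solutions were constructed by Krieger, Schlag and Tataru \cite{KST}; see also \cite{KS2,DHKS}. They concentrate a copy of the ground state
\[W(x)=(1+|x|^2/3)^{-1/2}.\]
Donninger and Krieger \cite{DK} found bounded solutions that concentrate $W$ in infinite time. Without radial symmetry the picture is richer. For instance, Chen, Holmer and Shen \cite{CHS} recently obtained type II blow-up with two concentric sign-changing bubbles.

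For the energy-critical heat equation, positivity is an obstruction to type II blow-up. This was shown for radial solutions by Matano and Merle \cite{MM}, and without symmetry, in dimensions at least seven, by Wang and Wei \cite{WW}. In three dimensions the wave equation also has an order structure, since its fundamental solution is a positive measure. The counterpart of the nonnegative data is the convex cone of data whose free evolution is nonnegative for $t\ge0$. This cone is invariant under the forward flow of \eqref{eq:nlw}. The question is whether it contains a type II blow-up solution. We show that it does not.

\subsection{Two known results}
For $|\ell|<1$, let $\Lambda_\ell$ be the Lorentz boost that maps the time axis to the line $x=\ell t$. Regard $W$ as a function of $P=(t,x)$ and put $W_\ell=W\circ\Lambda_\ell^{-1}$. In this paper, a \emph{soliton} is a function $\lambda^{-1/2}W_\ell((P-P_0)/\lambda)$. Its scale is $\lambda$ and its axis is the line $P_0+\R(1,\ell)$.

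\begin{thmx}[Duyckaerts, Jia, Kenig and Merle \cite{DJKM}]\label{thm:A}
Let $u\ge0$ solve \eqref{eq:nlw}, with $\vec u$ bounded in $\cH$ on $[0,T_+)$. There are times $t_n\uparrow T_+$, a finite energy free wave $v_L$, and solitons $Q_{1n},\dots,Q_{Jn}$ with velocities independent of $n$, such that
\begin{equation}\label{eq:res}
\Big\|\vec u(t_n)-\vec v_L(t_n)-\sum_{j=1}^J\vec Q_{jn}(t_n)\Big\|_\cH\to0.
\end{equation}
Their scales $\lambda_{jn}$ and their centers $x_{jn}$ at time $t_n$ satisfy
\[\frac{\lambda_{in}}{\lambda_{jn}}+\frac{\lambda_{jn}}{\lambda_{in}}+\frac{|x_{in}-x_{jn}|}{\lambda_{jn}}\to\infty\quad\text{for }i\ne j.\]
If $T_+<\infty$, then $J\ge1$ and $\lambda_{jn}\to0$.
\end{thmx}
This is \cite[Theorem 1.1]{DJKM} for nonnegative $u$. The profiles are then nonnegative, so they are ground states by \cite{CGS}. For $T_+<\infty$, that theorem is stated near each of the finitely many singular points. As remarked there, one sequence $t_n$ serves all of them. Away from them $\vec u(t)$ converges strongly \cite[Section 3]{DKM1}. Together these facts give \eqref{eq:res}.

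Let $V=5W^4$. The operator $-\Delta-V$ has one negative eigenvalue $-k^2$, with an exponentially decaying eigenfunction $Y>0$.

\begin{thmx}[Duyckaerts and Merle \cite{DM}; Krieger, Nakanishi and Schlag \cite{KNS}]\label{thm:B}
There are radial solutions $W^\pm$ of $\Box u=u^5$ such that $\vec W^\pm(t)\to(W,0)$ in $\cH$ and
\[W^\pm(t)=W\pm e^{kt}Y+O(e^{2kt})\quad\text{in }\dot H^1\qquad\text{as }t\to-\infty.\]
The solution $W^-$ is global and scatters as $t\to+\infty$. Every solution with $\vec u(t)\to(W,0)$ in $\cH$ as $t\to-\infty$ is $W$ or a time translate of $W^+$ or $W^-$.
\end{thmx}
Up to time reversal, this follows from \cite[Theorems 1 and 2]{DM} and \cite[Corollary 2]{KNS}.

\subsection{Main results}
Let $u_L$ be the free wave with data $(u_0,u_1)$.

\begin{assum}\label{ass}
The solution $u$ of \eqref{eq:nlw} satisfies
\[u_L\ge0\ \text{ on }[0,T_+)\times\R^3\qquad\text{and}\qquad E_0:=\sup_{0\le t<T_+}\|\vec u(t)\|_\cH<\infty.\]
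\end{assum}

\begin{thm}\label{thm:1}
If Assumption \ref{ass} holds, then $T_+=\infty$.
\end{thm}

The second theorem excludes concentration in infinite time.

\begin{thm}\label{thm:2}
If Assumption \ref{ass} holds, then
\[\lim_{r\to0}\ \sup_{t\ge0,\ x\in\R^3}\int_{B_r(x)}u(t,y)^6\,dy=0.\]
If in addition $u_L$ is bounded on $[0,\infty)\times\R^3$, then so is $u$.
\end{thm}

\begin{rmk}
(1) The sign condition cannot be dropped, by \cite{KST,DK}. Note that the data $(W,0)$ satisfy it.

\smallskip\noindent(2) Theorem \ref{thm:2} has no parabolic counterpart. The three-dimensional energy-critical heat equation has positive global solutions that are unbounded \cite{dPMW}.

\smallskip\noindent(3) Blow-up with unbounded norm does occur in this class, for example for large multiples of $(0,u_1)$ with $0\le u_1\in C_c^\infty$ and $u_1\neq0$. We do not describe such solutions. We also do not prove that a global solution is automatically bounded in $\cH$.
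\end{rmk}

\begin{cor}\label{cor}
Let $(u_0,u_1)\in\cH$. Assume either that $-\Delta u_0\ge0$ and $u_1\ge0$, or that $u_0\ge0$ and $u_1\ge|\nabla u_0|$. If $T_+<\infty$, then $\limsup_{t\to T_+}\|\vec u(t)\|_\cH=\infty$.
\end{cor}

\subsection{Related results}
Type II blow-up does not occur below the energy of $W$ \cite{KM}. Bounded radial solutions were classified by Duyckaerts, Kenig and Merle \cite{DKM3}, who also considered positive radial solutions in \cite{DKM2}. Beceanu and Soffer \cite{BS} used the positivity of the free flow to construct large global solutions by comparison. The role of the zero energy resonance of $-\Delta-V$ in the dynamics of the scale was analyzed by Krieger and Schlag \cite{KS1}.

The closest earlier obstruction by sign that we know is due to Jendrej \cite{J}. For radial type II solutions with one bubble, he proved that a sufficiently regular asymptotic profile cannot be negative at the origin. Theorem \ref{thm:1} differs in that its hypothesis is on the initial data, and it allows any number of moving bubbles.

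\subsection{Novelty of the proof}
The argument rests on three observations.

\smallskip\noindent(1) Formally, a soliton of scale $\lambda$ in an incoming field $h$ obeys $\frac{d}{dt}\sqrt{3\lambda}=h$. Under Assumption \ref{ass}, the data and the other bubbles all contribute to $h$ with a positive sign. Proposition \ref{pr:scale} is a rigorous form of this law for an isolated soliton, and we apply it to the most concentrated one. The elliptic version of this device is to test with the dilation of the most concentrated bubble. It is used by Deng, Sun and Wei \cite{DSW} and, with a positive background, by Chen and Kim \cite{CK}; see also \cite{BC}.

\smallskip\noindent(2) Every blow-up limit of $u$ dominates both the retarded and the advanced potential of its nonlinearity. So the scale law applies to it in both directions of time, and this prevents two solitons from interacting.

\smallskip\noindent(3) Theorem \ref{thm:A} gives no information between the times $t_n$. One must exclude that radiation refocuses there and creates new bubbles. The energy flux through light cones would exclude this, as in the defocusing theory \cite{Jo,G}, but here the flux has no sign. We bound it by noting that each soliton crosses a light cone only once.

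\smallskip
The first exit argument in Section \ref{se:4} is in the tradition of no-return lemmas such as that of \cite{JL}. We also use Kaplan's eigenfunction method \cite{Ka}, a level set proof of the refined Sobolev inequality in the manner of \cite{L}, and norms with the time variable inside, as in \cite{BG}.

\subsection{Structure of the paper}
Section \ref{se:2} introduces the blow-up limits. Section \ref{se:3} proves the scale law. Section \ref{se:4} shows that no new soliton appears near $T_+$. Section \ref{se:5} proves the main results. Appendix \ref{ap:A} collects some estimates, and Appendix \ref{ap:B} contains a linear Liouville theorem.

\subsection{Conventions}
\begin{itemize}
\item[-] We write $e_0=(1,0)\in\R^{1+3}$, $\jb{x}=(1+|x|^2)^{1/2}$ and $\cC_L=(-L,L)\times B_L$. The spherical mean of $\psi$ about the time axis is $\bar\psi$.

\item[-] The retarded and advanced potentials are
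\[\cR F(t,x)=\int_{\R^3}\frac{F(t-|x-y|,y)}{4\pi|x-y|}dy,\qquad \cA F(t,x)=\int_{\R^3}\frac{F(t+|x-y|,y)}{4\pi|x-y|}dy.\]
They preserve positivity, are adjoint to each other, and commute with boosts. Every soliton satisfies $Q=\cR(Q^5)=\cA(Q^5)$.

\item[-] Let $Z=-x\cdot\nabla W-W/2$, so that $Z(0)=-1/2$ and $|x|Z\to\sqrt3/2$ at infinity. The solutions $f=O(\jb{x}^{-1})$ of $-\Delta f=Vf$ are spanned by $Z$ and the $\pa_iW$ \cite{BE}. The tangent space of the soliton family at $W$ is
\[\cT=\operatorname{span}\{Z,\ \pa_iW,\ t\pa_iW:\ i=1,2,3\}.\]

\item[-] A \emph{point} is a triple $p=(t,x,\mu)\in\R^{1+3}\times(0,\infty)$, with position $P=(t,x)$ and scale $\mu$. Distances between points refer to the metric $\mu^{-2}(dt^2+dx^2+d\mu^2)$. We set
\[v_p(P')=\mu^{1/2}v(P+\mu P'),\qquad c_v(p)=\|v_p\|_{L^2((-1,0)\times B_1)}.\]

\item[-] A \emph{graph in} a closed interval $I$ is a $1$-Lipschitz map $\vt:\R^3\to I$. The trace of $v$ on it is $x\mapsto v(\vt(x),x)$. We let $\Fl(v;I)$ be the supremum of the $\dot H^1$-norms of these traces. The part of a light cone inside $I\times\R^3$ lies on such a graph.

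\item[-] Constants may depend on $E_0$. We fix $\ell_0<1$ such that $\|\vec W_\ell\|_\cH\le E_0$ implies $|\ell|\le\ell_0$, and put $\ell_1=(1+\ell_0)/2$.
\end{itemize}

\section{Blow-up limits}\label{se:2}
From now on, $u$ satisfies Assumption \ref{ass}.

\subsection{Setting of the problem}
Let $\rho=u^5\one_{0\le t<T_+}$. For $b<T_+$, let $z_b$ be the free wave with data $\vec u(b)$ at time $b$. Duhamel's formula gives
\begin{equation}\label{eq:zb}
u_L+\cR(\rho\one_{t<b})=z_b+\cA(\rho\one_{t<b}).
\end{equation}
This function equals $u$ on $[0,b]$ and is a free wave before and after that interval. Its energy norm is therefore at most $E_0$ at all times.

If $u\ge0$ up to time $b$, then $z_b\ge0$ on $[b,T_+)$, so the Picard iterates starting from time $b$ are nonnegative. Hence $u\ge0$ on $[0,T_+)\times\R^3$.

Let $b\to T_+$ along a sequence for which $z_b$ converges weakly to a finite energy free wave $z$. By monotone convergence in \eqref{eq:zb}, $u$ extends to $\R^{1+3}$ so that
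\begin{equation}\label{eq:two}
u=u_L+\cR\rho=z+\cA\rho,\qquad \|\vec u\|_{L^\infty(\R;\cH)}\le E_0 .
\end{equation}

Let $p_n$ be a sequence of points leaving every compact set. Along a subsequence, $u_{p_n}$ converges in $C_{\rm loc}(\R;L^q_{\rm loc})$ for all $q<6$. We call its limit a \emph{blow-up limit}. Along such a sequence, the rescalings of a fixed finite energy free wave tend to zero in the same sense, and their Cauchy data tend weakly to zero.

\subsection{Preliminary computations}
\begin{lemma}\label{le:lim}
Every blow-up limit $U$ satisfies $U\ge0$, $\Box U=U^5$, $\|\vec U\|_{L^\infty\cH}\le E_0$, and
\begin{equation}\label{eq:pos}
U\ge\cR(U^5),\qquad U\ge\cA(U^5)\qquad\text{on }\R^{1+3}.
\end{equation}
\end{lemma}
\begin{proof}
Outside $[0,T_+)\times\R^3$, the function $u$ equals $u_L$ or $z$, whose rescalings vanish in the limit. So $U\ge0$, and the rescalings of $\rho$ converge to $U^5$ in $L^1_{\rm loc}$. Now apply Fatou's lemma to \eqref{eq:two}.
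\end{proof}

\begin{lemma}\label{le:good}
Let $t_n$ be as in Theorem \ref{thm:A}. A blow-up limit along points $(t_n',x_n,\mu_n)$ with $|t_n'-t_n|=O(\mu_n)$ is zero or a soliton on all of $\R^{1+3}$.
\end{lemma}
\begin{proof}
We may assume that $t_n'=t_n$. By Theorem \ref{thm:A}, the rescaled data converge weakly to $\vec Q(0)$, where $Q$ is zero or a soliton. For $t>0$, the free wave with these data is $\cR(Q^5\one_{t<0})$. Hence
\begin{equation}\label{eq:duh}
U=\cR(Q^5\one_{t<0})+\cR(U^5\one_{t>0})\quad\text{for }t>0.
\end{equation}
By convexity, $U-Q\ge\cR(5Q^4(U-Q)\one_{t>0})$ there. Since $(U-Q)_-\le Q$ is bounded, Gronwall's inequality gives $U\ge Q$ for $t>0$. In the same way $U\ge Q$ for $t<0$. By \eqref{eq:pos} and \eqref{eq:duh},
\[0\le U-\cR(U^5)=\cR\big((Q^5-U^5)\one_{t<0}\big)\le0\quad\text{for }t>0.\]
So $U=Q$ for $t<0$. Reversing time gives $U=Q$ for $t>0$.
\end{proof}

\section{The scale of an isolated soliton}\label{se:3}
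In this section, $I$ is an open interval and $v\ge0$ is a function on $\R^{1+3}$ such that
\begin{equation}\label{eq:ret}
v=h_0+\cR(v^5),\qquad h_0\ge0,\qquad \Box h_0=0\qquad\text{on }I\times\R^3,
\end{equation}
where all terms are locally integrable. This holds for $u\one_{0<t<T_+}$ with $h_0=u_L$. By Lemma \ref{le:lim}, it also holds with $I=\R$ for every blow-up limit and for its time reversal.

\subsection{Setting of the problem}
We use the norms
\[\|F\|_*=\|F\|_{L^1_xL^\infty_t}+\|\cR|F|\|_{L^\infty}+\|\cA|F|\|_{L^\infty}\]
and
\[\|\psi\|_w=\sup_P\frac{\|\psi\|_{L^1(P+\cC_1)}}{w(P)},\qquad w(t,x)=\frac{(1+|t|+|x|)^{5/2}}{1+|x|}.\]
Let $\cG\psi=\cR(V\psi)$. Split $\cG=\cG_L+\cG^L$, where $\cG_L\psi=\cR(\chi_LV\psi)$ and $\chi_L$ is a radial cut-off equal to $1$ on $B_{L/2}$ and supported in $B_L$. By Lemma \ref{le:G}, we can fix $r_0\ge2$ such that $\cG^{r_0}$ has norm at most $1/2$ with respect to $\|\cdot\|_w$.

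A \emph{frame} is a map $g(P)=P_0+\lambda\Lambda_\ell P$ with $P_0=(t_0,x_0)$ and $|\ell|\le\ell_1$. We write $v^g=\lambda^{1/2}v\circ g$, and use the same notation for compositions and inverses of frames. A frame is \emph{$\delta$-regular} if
\[g(\cC_{1/\delta})\subset I\times\R^3\qquad\text{and}\qquad\big\|(v^g-W)^4\one_{\cC_{1/\delta}}\big\|_*\le\delta .\]
Fix $0\le\chi\in C_c^\infty(\cC_1)$, radial in $x$ and even in $t$, with $\int\chi Z^2=1$. A \emph{$\delta$-regular curve} is a smooth curve of $\delta$-regular frames $g_s$, parametrized by $ds=\sqrt{1-|\ell|^2}\,dt_0/\lambda$, such that
\begin{equation}\label{eq:orth}
\int\ve_s\,\chi\varphi=0\quad\text{for all }\varphi\in\cT,\qquad\text{where }\ve_s:=v^{g_s}-W .
\end{equation}
Along such a curve we set
\[m(s)=\|\ve_s\|_{L^1(\cC_{2r_0})},\qquad\sigma=\frac{\dot\lambda}{\lambda},\qquad\zeta=\Big(\sigma,\ \dot\ell,\ \frac{\dot x_0-\ell\dot t_0}{\lambda}\Big).\]
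For small $\delta$ we have $m\lesssim\delta^{1/4}$. Since $v\ge0$, convexity gives
\begin{equation}\label{eq:N}
N_s:=(W+\ve_s)^5-W^5-V\ve_s\ge(\ve_s)_+^5\qquad\text{on }\R^{1+3}.
\end{equation}

We have $\frac{d}{ds}v^{g_s}=(\pa_t+X_s)v^{g_s}$, where $X_s$ is an infinitesimal symmetry depending linearly on $\zeta$. The map $\zeta\mapsto X_sW$ is an isomorphism onto $\cT$, uniformly for $|\ell|\le\ell_1$, and the radial part of $X_sW$ is $-\sigma Z$. Differentiate \eqref{eq:orth} and move all derivatives onto $\chi\varphi$. For small $\delta$ this yields
\begin{equation}\label{eq:mod}
|\zeta|\lesssim m,\qquad\sigma=\jb{\pa_t\ve_s,\chi Z}+O(m^2).
\end{equation}

\begin{prop}\label{pr:scale}
There are $\delta_0,c_0>0$ with the following property. Let $(g_s)_{s_1\le s\le s_2}$ be a $\delta_0$-regular curve, and let $D(s)=\min\{s-s_1,s_2-s\}$.

\smallskip\noindent\textup{(1)} We have $\lambda(s_2)\ge c_0\lambda(s_1)$.

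\smallskip\noindent\textup{(2)} Suppose that \eqref{eq:ret} also holds with $\cA$ in place of $\cR$, for another $h_0$. Then $|\zeta(s)|\lesssim\jb{D(s)}^{-5/2}$. Moreover, for every $L\ge1$,
\begin{equation}\label{eq:dec}
\int_{\cC_L}\big(|\ve_s|+\cR N_s\big)\le C_LD(s)^{-5/2}\qquad\text{whenever }D(s)\ge C_L.
\end{equation}
\end{prop}

\subsection{Preliminary computations}
For a curve defined on $[s-S,s+S]$, put
\[\Gamma_S(s)=\int_{-S}^S\jb{r}^{-3/2}m(s+r)\,dr+S^{-5/2}.\]
We abbreviate $\Gamma=\Gamma_S(0)$, $\ve=\ve_0$ and $N=N_0$.

\begin{lemma}\label{le:apr}
Let $L\ge1$, and let $\Gamma$ be small in terms of $L$. Then $\|\ve_-\|_w\lesssim\Gamma$, and
\begin{equation}\label{eq:apr}
\int F\big(|\ve|+\cR(N+V|\ve|)\big)\le C_L\Gamma\|F\|_*\qquad\text{for all }F\ge0\text{ supported in }\cC_L .
\end{equation}
\end{lemma}
\begin{proof}
\textbf{Step 1.} For $|s|\le S$ we have $\int_{-|s|}^{|s|}m\le\Gamma\jb{s}^{3/2}$. Write $g_0^{-1}g_s=se_0+\Phi_s$, and let $S_*=c\Gamma^{-2/5}\le S$ with $c$ small. Integrating \eqref{eq:mod} gives
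\begin{equation}\label{eq:drift}
|\nabla\Phi_s-\mathrm{Id}|\lesssim\Gamma\jb{s}^{3/2},\qquad|\Phi_s(0)|\lesssim\Gamma\jb{s}^{5/2}\qquad\text{for }|s|\le S_* .
\end{equation}
By definition,
\begin{equation}\label{eq:shift}
\ve(\cdot+se_0)=\big(W^{\Phi_s^{-1}}-W\big)+\ve_s^{\Phi_s^{-1}}.
\end{equation}
Each unit interval in $[-S,S]$ contains a value $s$ with $m(s)\lesssim\Gamma\jb{s}^{3/2}$. Therefore
\begin{equation}\label{eq:core}
\|\ve\|_{L^1((t-1,t+1)\times B_{r_0})}\lesssim\Gamma\jb{t}^{5/2}\qquad\text{for }|t|\le S_* .
\end{equation}

\textbf{Step 2.} The tilted slab $g_0^{-1}(I\times\R^3)$ contains points close to $\pm S_*e_0$, so it contains $\cC_{c'S_*}$ for some $c'>0$. In this slab, subtracting $W=\cR(W^5)$ from \eqref{eq:ret} gives
\begin{equation}\label{eq:eps}
\ve=h_0^{g_0}+\cR N+\cG\ve\ \ge\ \cG\ve .
\end{equation}
So $\ve_-\le\cG\ve_-$ on $\cC_{c'S_*}$. Outside this cylinder, $\ve_-\le W\lesssim\Gamma w$. With \eqref{eq:core}, we obtain $\|\ve_-\|_w\le\frac12\|\ve_-\|_w+C\Gamma$. This norm is finite because $\ve_-$ is bounded, and the first claim follows.

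Next, let $\Psi=h_0^{g_0}+\cR(N+V|\ve|)$. By \eqref{eq:eps}, $|\ve|\le\Psi=\ve+2\cG\ve_-$. Hence the integral of $\Psi$ over $(-5L,5L)\times B_1$ is at most $C_L\Gamma$. Lemma \ref{le:pot} now gives \eqref{eq:apr}.
\end{proof}

The next lemma is the linear form of the scale law.

\begin{lemma}\label{le:lin}
There is a function $\kappa$ on $\R$, with $|\kappa(t)|\lesssim\jb{t}^{-2}$ and $\int\kappa>0$, which has the following property. Let $\psi$ be a Radon measure on $\R^{1+3}$ such that $\cG|\psi|$ is locally finite and
\[\Box\psi=V\psi,\qquad\psi\ge\cG\psi,\qquad\|\psi_-\|_w<\infty,\qquad|\bar\psi|(te_0+\cC_1)\lesssim\jb{t}^{3/2}.\]
Let $\sigma_\psi(s)=\jb{\pa_t\psi(\cdot+se_0),\chi Z}$, and assume that $\jb{s}^{-3/2}\sigma_\psi\in L^1$. Then $(\kappa*\sigma_\psi)(0)\ge0$, and equality implies that $\psi\in\cT$.
\end{lemma}
\begin{proof}
First replace $\psi$ by its convolution in $t$ with a nonnegative mollifier. By elliptic regularity $\psi$ is then smooth, and $\phi(t):=\psi(t,0)=O(\jb{t}^{3/2})$. The function $y=r\bar\psi$ solves
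\[y_{rr}=y_{tt}-Vy,\qquad y(t,0)=0,\qquad y_r(t,0)=\phi(t).\]
Solve this problem with $r$ as the evolution variable. Since $\int_0^\infty rV\,dr<\infty$, d'Alembert's formula and Gronwall's inequality give
\begin{equation}\label{eq:side}
r\bar\psi(t,r)=\int_{-r}^re(s,r)\phi(t-s)\,ds,
\end{equation}
where $e$ is bounded and even in $s$. The solution $Z$ shows that $\int_{-r}^re(s,r)\,ds=-2rZ(r)$.

The function $h=\psi-\cG\psi$ is a nonnegative free wave. Let $H(t)=\bar h(t,0)$. By \eqref{eq:side},
\[H=\phi-k_1*\phi,\qquad k_1(t)=\one_{t>0}\int_{t/2}^\infty V(r)e(t-r,r)\,dr=O(\jb{t}^{-3}).\]
From $Z=(-\Delta)^{-1}(VZ)$ we get
\[\int k_1=-2\int_0^\infty VZr\,dr=1,\qquad\int tk_1\,dt=-2\int_0^\infty VZr^2\,dr=-\sqrt3 .\]
So $K(t):=\one_{t>0}\int_t^\infty k_1$ satisfies $|K|\lesssim\jb{t}^{-2}$ and $\int K=-\sqrt3$. Its derivative is the Dirac mass minus $k_1$.

Again by \eqref{eq:side}, $\sigma_\psi=(k_0*\phi)'$, where $k_0$ is bounded and compactly supported, and $\int k_0=-2$. An integration by parts gives
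\[K*\sigma_\psi=k_0*H .\]
Let $\omega(t)=\jb{t/L_0}^{-2}$, with $L_0$ so large that $-\omega*k_0\ge\omega$, and define $\kappa=-\omega*K$. Then $\kappa$ has the stated decay and a positive integral. Moreover,
\begin{equation}\label{eq:H}
(\kappa*\sigma_\psi)(0)\ge\int\omega H\ge0 .
\end{equation}
Letting the mollifier shrink proves the inequality for the original $\psi$.

Suppose that equality holds. Then $\int\omega H\to0$ as the mollifier shrinks. Since $2r\bar h(t,r)=\int_{t-r}^{t+r}H$ and $h\ge0$, the original $\psi$ satisfies $\psi=\cG\psi$. For each mollification, \eqref{eq:side} gives $|\bar\psi|\lesssim w$. Hence $\overline{|\psi|}=\bar\psi+2\overline{\psi_-}$ has finite $w$-norm. By Lemma \ref{le:liou}, each mollification belongs to $\cT$, and so does $\psi$.
\end{proof}

\subsection{Proof of Proposition \ref{pr:scale}}
The proposition follows by integrating the next inequality.

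\begin{lemma}\label{le:key}
There are $C_0,S_0,\delta_0>0$ such that every $\delta_0$-regular curve defined on $[s-S,s+S]$, with $S\ge S_0$, satisfies
\begin{equation}\label{eq:key}
m(s)\le C_0\int_{-S}^S\kappa(r)\sigma(s-r)\,dr+\frac1{100}\Gamma_S(s).
\end{equation}
\end{lemma}
\begin{proof}
Take $s=0$ and call the integral $B$. Consider any sequence of functions $v_n$ satisfying \eqref{eq:ret}, with $\delta_n$-regular curves on $[-S_n,S_n]$, where $\delta_n\to0$ and $S_n\to\infty$. Then $\Gamma_n\to0$. Let $\psi_n$ be the remainder at $s=0$ divided by $\Gamma_n$, and write $N_n$ for the corresponding nonlinear term.

\medskip\noindent\textbf{Step 1.} By Lemma \ref{le:apr}, $\|(\psi_n)_-\|_w$ is bounded, and $\psi_n$ and $\cG|\psi_n|$ are bounded in $L^1_{\rm loc}$. Along a subsequence, $\psi_n$ converges weakly to a Radon measure $\psi$.

For each $\alpha>0$ we have $N\le\alpha|\ve|+C_\alpha|\ve|^5$. Taking $F=\ve^4\one_{\cC_L}$ in \eqref{eq:apr}, we see that $N_n/\Gamma_n\to0$ in $L^1_{\rm loc}$. Hence $\Box\psi=V\psi$. By \eqref{eq:eps} and Lemma \ref{le:G}, on any compact set and for large $n$,
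\begin{equation}\label{eq:trunc}
\psi_n\ge\cG_L\psi_n-\cG^L(\psi_n)_-,\qquad\|\cG^L(\psi_n)_-\|_w\lesssim L^{-1/2}.
\end{equation}
Letting $n\to\infty$ and then $L\to\infty$ gives $\psi\ge\cG\psi$.

Now divide \eqref{eq:shift} by $\Gamma_n$, for bounded $s$. By \eqref{eq:drift}, the first term on the right is asymptotic to an element of $\cT$ whose radial part is $O(\jb{s}^{3/2})Z$. Choosing $s$ as in the proof of \eqref{eq:core}, we obtain $|\bar\psi|(te_0+\cC_1)\lesssim\jb{t}^{3/2}$.

Since $\jb{\pa_t\varphi,\chi Z}=0$ for $\varphi\in\cT$, it also follows from \eqref{eq:mod} that $\sigma_n/\Gamma_n\to\sigma_\psi$ pointwise and locally boundedly. The functions $\jb{s}^{-3/2}\sigma_n/\Gamma_n$ are bounded in $L^1(-S_n,S_n)$, and $\kappa$ decays faster than $\jb{s}^{-3/2}$. So Lemma \ref{le:lin} applies, and
\begin{equation}\label{eq:Blim}
B_n/\Gamma_n\to(\kappa*\sigma_\psi)(0)\ge0 .
\end{equation}

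\medskip\noindent\textbf{Step 2.} We claim that $m_n(0)/\Gamma_n\to0$ if the limit in \eqref{eq:Blim} is zero.

In that case $\psi\in\cT$, so $\psi=0$ by \eqref{eq:orth}. Using \eqref{eq:trunc} twice, we find that $\psi_n\ge\cG_L^2\psi_n$ on compact sets, up to an error of $w$-norm $O(L^{-1/2})$. By Lemma \ref{le:G}(2), $\cG_L^2\psi_n\to0$ in $L^1_{\rm loc}$. Thus $(\psi_n)_-\to0$ in $L^1_{\rm loc}$. Since $\psi_n\rightharpoonup0$, it follows that $\psi_n\to0$ in $L^1_{\rm loc}$. This proves the claim.

\medskip\noindent\textbf{Step 3.} There is $C_0$ such that $m(0)\le C_0B_++\Gamma/200$ whenever $\delta$ and $1/S$ are small. Otherwise we could find a sequence with $m_n(0)>n(B_n)_++\Gamma_n/200$. Since $m_n(0)\lesssim\Gamma_n$, the limit in \eqref{eq:Blim} would vanish, contradicting Step 2.

With this $C_0$ fixed, \eqref{eq:Blim} shows that $C_0B_-\le\Gamma/200$ when $\delta$ and $1/S$ are small enough. The two bounds give \eqref{eq:key}.
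\end{proof}

\begin{proof}[Completion of the proof of Proposition \ref{pr:scale}]
We may assume that $m\le1$.

\smallskip\noindent(1) Use \eqref{eq:key} with $S=D(s)$, and integrate over $\{D\ge S_0\}$. The integral of $\Gamma$ is at most $6\int m+C$. In the other term, $\sigma(s')$ appears with the weight $\int\kappa+O(\jb{D(s')}^{-1})$. Since $|\sigma|\lesssim m\le1$, we obtain
\[\int_{s_1}^{s_2}m\le C_0\Big(\int\kappa\Big)\log\frac{\lambda(s_2)}{\lambda(s_1)}+\frac12\int_{s_1}^{s_2}m+C .\]
As $\int\kappa>0$, the logarithm is bounded below.

\smallskip\noindent(2) Apply \eqref{eq:key} to $v$ and to its time reversal, and average the results:
\[m(s)\le\frac{C_0}2\int_{-S}^S\kappa(r)\big(\sigma(s-r)-\sigma(s+r)\big)dr+\frac1{100}\Gamma_S(s).\]
Let $\tilde m$ be the convolution of $m$ with $L^{-1}(1-|\cdot|/L)_+$. Fix $s_0$ with $D(s_0)$ large, take $S=D(s_0)/4$, and convolve the inequality with the same kernel. After convolution, the difference $\sigma(s-r)-\sigma(s+r)$ is bounded by $C\min\{|r|/L,1\}\sup\tilde m$. So the integral is $O(L^{-1}\log L)\sup\tilde m$. For a large fixed $L$, it follows that
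\[\tilde m(s_0)\le\frac1{12}\sup_{|s-s_0|\le D(s_0)/2}\tilde m(s)+CD(s_0)^{-5/2}.\]
Multiply by $D(s_0)^{5/2}$ and take the supremum. Since $2^{5/2}<12$, we get $\tilde m\lesssim D^{-5/2}$. Hence $\Gamma_{D(s)/2}(s)\lesssim D(s)^{-5/2}$ for large $D(s)$. Now \eqref{eq:apr} gives \eqref{eq:dec}, and \eqref{eq:mod} gives the bound on $\zeta$.
\end{proof}

\section{No soliton is created near the maximal time}\label{se:4}
\subsection{Setting of the problem}
We compare functions on the half-space $\{t<0\}$ by the metric
\[d(v,v')=\sum_{j\ge1}2^{-j}\min\big\{1,\|v-v'\|_{L^2((-j,0)\times B_j)}\big\}.\]
Let $W^\tau=W^-(\cdot+\tau e_0)$ for $\tau\in\R$, let $W^{-\infty}=W$, and put $W_\ell^\tau=W^\tau\circ\Lambda_\ell^{-1}$. Let $\cK$ consist of $0$ and the functions
\[\mu^{-1/2}W_\ell^\tau\Big(\frac t\mu,\frac{x-y}\mu\Big),\qquad\tau\in[-\infty,\infty),\quad|\ell|\le\ell_0,\quad y\in\R^3,\quad\mu>0 .\]
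By Theorem \ref{thm:B}, this parametrization is continuous and injective for $d$. It tends to $0$ when the parameters leave every compact set. Thus $\cK$ is compact, and the parametrization is a homeomorphism onto $\cK\setminus\{0\}$. We let $\cK_{\rm sol}\subset\cK$ consist of $0$ and the elements with $\tau=-\infty$.

A function $v$ satisfies condition $(H_\delta)$ on $[a,b]$ if, for every point $p$ with $a\le t\le b$ and $\mu\le(b-a)/\delta$,
\[d(v_p,\cK)\le\delta,\qquad\text{and moreover}\quad d(v_p,\cK_{\rm sol})\le\delta\ \text{ if }t\le a+\mu/\delta .\]
We allow $a=-\infty$. The goal of this section is the following result.

\begin{prop}\label{pr:H}
For every $\delta>0$ there is $a<T_+$ such that $u$ satisfies $(H_\delta)$ on $[a,b]$ for all $b\in(a,T_+)$.
\end{prop}

\subsection{Preliminary computations}
In this subsection, $v$ is either $u$, with $[a,b]\subset[0,T_+)$, or a blow-up limit, with $a=-\infty$ and $b=0$. We assume $(H_\delta)$. The parameters $\eta,\gamma,\theta,\delta$ are chosen small in this order.

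A \emph{tube} is a locally Lipschitz curve $p(t)=(t,x(t),\mu(t))$, with $a\le t\le b$ and $\mu\le(b-a)/\delta$, such that
\[\inf_{|\ell|\le\ell_0}d(v_{p(t)},W_\ell)\le\gamma,\qquad|x'|\le\ell_1,\qquad|\mu'|\le\theta .\]
We measure its length by $\int dt/\mu$. We require that, followed backward in time, it either reaches the time $a$ or has infinite length. For $v=u$ it always reaches $a$, because the continuity of $\vec u$ bounds its scale from below. A \emph{tube point} is a point lying on some tube.

\begin{lemma}\label{le:tube}
There is $C_1=C_1(\eta,\gamma)$ with the following property. If $a\le t\le b$, $\mu\le b-a$ and $c_v(p)\ge\eta$, then $p$ lies within distance $C_1$ of a tube point whose time is at most $t$.
\end{lemma}
\begin{proof}
Here $o(1)$ refers to $\delta\to0$. Let $\cK_\tau=\{W_\ell^{\tau'}:\tau'\le\tau,\ |\ell|\le\ell_0\}$. Choose $\tau_0$ so that $d(W_\ell^\tau,W_\ell)\le\gamma/2$ for all $\tau\le\tau_0$ and $|\ell|\le\ell_0$.

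An element of $\cK$ within $\delta$ of $v_p$ has its parameters in a compact set determined by $\eta$. Go back along its axis by a bounded amount and adjust the scale. We reach a point $p'$ with $d(v_{p'},\cK_{\tau_0-1})=o(1)$. If $t\le a+\mu/\delta$, the element can be taken in $\cK_{\rm sol}$, and there is no need to go back in time. In either case $t'\ge a$.

By $(H_\delta)$, the function $v_{p'}$ is within $\delta$ of an element of $\cK$, and this element is within $o(1)$ of $\cK_{\tau_0-1}$. The parametrization of $\cK\setminus\{0\}$ is a homeomorphism. So a change of $(x',\mu')$ of size $o(\mu')$ turns the element into one of $\cK_{\tau_0}$. After this correction, the error is controlled by $\delta$ alone and does not depend on the previous error.

Now follow the axis backward for one unit of proper time. At the new point, $v$ is again within $o(1)$ of $\cK_{\tau_0-1}$, so the step can be repeated. Joining the corrected points by segments produces a tube. Its scale changes by at most $\theta(b-a)$, so it stays in the range covered by $(H_\delta)$.
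\end{proof}

\begin{lemma}\label{le:flux}
There are $M$ and $\delta_1$, depending only on $E_0$, such that $\Fl(u;[a,b])\le M$ whenever $u$ satisfies $(H_\delta)$ on $[a,b]$ with $\delta\le\delta_1$.
\end{lemma}
\begin{proof}
Let $f$ be the trace of $u$ on a graph $\vt$ in $[a,b]$. Apply Lemma \ref{le:sob} with $E=\R^3$ and $\mu_0=b-a$, and fix $\eta$ so that the coefficient of $\|\nabla f\|_2^2$ is at most one. We have $\|f-u(a)\|_2\le E_0\mu_0$ and
\[\min\{f^6,C\mu_0^{-3}\}\lesssim u(a)^6+\mu_0^{-2}|f-u(a)|^2.\]
Therefore $\int f^6\le\|\nabla f\|_2^2+C+C\operatorname{Vol}(\cB)$. By \eqref{eq:en}, it suffices to bound $\operatorname{Vol}(\cB)$.

For small $\gamma$, two tube points with the same time are at distance at most $1$ or at least $10$. By continuity, the same alternative holds at all common times of two tubes. This divides the tubes into classes.

We count the classes at time $a$. Near each tube point with $t=a$, the mean of $u(a)$ over $B_\mu(x)$ is at least $c\mu^{-1/2}$. The set of all such $(x,\mu)$ has volume at most $C\int(u(a)^*)^6\le C$, where $u(a)^*$ is the maximal function. So the number of classes is bounded.

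By Lemma \ref{le:tube}, each element of $\cB$ is at bounded distance from the projection of a tube point with
\begin{equation}\label{eq:cross}
|t-\vt(x(t))|\le C_2\mu(t),\qquad C_2=C_2(\eta,\gamma).
\end{equation}
Along a tube, $t-\vt(x(t))$ increases with slope at least $1-\ell_1$, while $|\mu'|\le\theta$. If $\theta$ is small in terms of $C_2$, the points of one class that satisfy \eqref{eq:cross} therefore form a set of bounded diameter. Hence $\operatorname{Vol}(\cB)\le C$.
\end{proof}

The constant $M$ is now fixed, and we choose $\eta,\gamma,\theta,\delta$ again, depending on $M$. Fix $L_1\ge20$ so that $g(\cC_{1/\delta_0})$ lies in the space-time ball of center $P_0$ and radius $L_1\lambda/8$ for every frame $g$. A \emph{satellite} of a tube point $p$ is a tube point $p'$ with
\[t'\le t,\qquad|P'-P|\le4L_1\mu,\qquad\mu'\le\theta\mu .\]

\begin{lemma}\label{le:shadow}
Assume that $\Fl(v;[a,b])\le M$. Take a piece of a tube on which no point has a satellite, and remove length $L_1$ from each end. What remains lies within distance one of the points $(P_0,\lambda)$ of a $\delta_0$-regular curve, at equal times.
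\end{lemma}
\begin{proof}
Let $p$ be a remaining point, and let $p_+$ be the point of the piece that is later by length $L_1$. Rescale so that $\mu=1$. The ball $O$ of center $P$ and radius $L_1/2$ lies between the times $a$ and $t_+$. On $O$, the function $v$ is close in $L^2$ to a soliton with center $P$ and scale one, with an error that tends to $0$ with $\gamma$.

The implicit function theorem gives a unique nearby frame with $t_0=t$ that satisfies \eqref{eq:orth}. It depends smoothly on $t$. Let $Q$ be its soliton. We must show that the frame is $\delta_0$-regular.

Elements of a fixed compact subset of $\cK\setminus\{0\}$ have $c\le\eta/4$ at all scales below some $\mu_1(\eta)$. Suppose that $c_v(p')\ge\eta$, where $P'\in O$ and $\mu'\le\mu_1/2$. Then $(H_\delta)$ at $p_+$ forces $\mu'\to0$ as $\delta\to0$. So Lemma \ref{le:tube} produces a satellite of $p_+$, which is excluded. Consequently $c_{v-Q}<2\eta$ on $O$ at these scales. At scales between $\mu_1/2$ and $1$, the same bound holds because $\gamma$ is small.

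By Lemma \ref{le:sob}, on every graph the trace of $v-Q$ has $L^6$-norm $O(\eta^{1/3})$ over the part lying in $g(\cC_{1/\delta_0})$. The constant depends only on $M$ and $L_1$. By \eqref{eq:hardy}, the two potential terms in the norm $\|\cdot\|_*$ are then $O(\eta)$. For the remaining term we use, on $\cC_{1/\delta_0}$,
\[\|\ve^4\|_{L^1_xL^\infty_t}\lesssim\|\ve\|_{L^4}^4+\|\ve\|_{L^6}^3\|\pa_t\ve\|_{L^2}=O(\eta).\qedhere\]
\end{proof}

\subsection{Proof of Proposition \ref{pr:H}}
The main step is a rigidity statement.

\begin{lemma}\label{le:rig}
Let $\delta$ be small. Let $U$ be a blow-up limit that satisfies $(H_\delta)$ on $(-\infty,0]$. Assume that $\Fl(U;(-\infty,0])\le M$ and that $U=\cR(U^5)$ for $t<0$. Then $U$ agrees on $\{t<0\}$ with an element of $\cK$.
\end{lemma}
\begin{proof}
By \eqref{eq:pos}, Proposition \ref{pr:scale}(2) applies to $U$. In particular, along a piece of tube without satellites, the scale varies only by a bounded factor.

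\medskip\noindent\textbf{Step 1.} We claim that there are no satellites.

Let $p_2$ be a satellite of $p_1$, and let $q=\mu_2/\mu_1\le\theta$. Follow the tube of $p_2$ backward for length $q^{-1/2}$, and suppose that this piece has no satellites. Then it stays within $Cq^{1/2}\mu_1$ of $P_2$. At its midpoint, Lemma \ref{le:shadow} and \eqref{eq:dec} give $\int_{\cC_1}\cR N_s\lesssim q^{5/4}$.

On the other hand, consider a backward light cone with vertex in $g_s(\cC_1)$, and its part at distance between $\mu_1$ and $2\mu_1$ from the vertex. There the soliton of $p_1$ is at least $c\mu_1^{-1/2}$. By \eqref{eq:trace}, the trace of $U$ is close to it in $L^2$, after rescaling. The soliton of $g_s$ is only $O(q^{1/2}\mu_1^{-1/2})$ there. So \eqref{eq:N} gives $\cR N_s\gtrsim q^{1/2}$ on $\cC_1$. For small $\theta$ this is a contradiction.

Hence some point $p_2'$ of the piece has a satellite. Choose it within length one of the first such point. Then $\mu_2'\le C\theta\mu_1$ and $|P_2'-P_1|\le5L_1\mu_1$. Repeating the argument yields tube points $p_j'$ with
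\[t'_{j+1}\le t_j',\qquad\mu'_{j+1}\le C\theta\mu_j',\qquad|P'_{j+1}-P_j'|\le5L_1\mu_j' .\]
Let $t_\infty=\lim t_j'$. At each scale $\mu_j'$, the function $U(t_\infty)$ is close to a soliton. So it has a definite amount of $L^6$-norm on each of infinitely many disjoint annuli. This contradicts $U(t_\infty)\in L^6$.

\medskip\noindent\textbf{Step 2.} Every tube has infinite length. By Step 1, $|\zeta(s)|\lesssim\jb{s}^{-5/2}$ along it, where $s\le0$ is measured from its end. Integrating, we see that its solitons converge as $s\to-\infty$ to a fixed soliton $Q$. The scale and velocity converge at the rate $|s|^{-3/2}$, and the position at the rate $|s|^{-1/2}$. The whole tube stays at bounded distance from the axis of $Q$ and has comparable scale. In the frame where $Q=W$, \eqref{eq:dec} gives, for each $L$, for $0\le h\le1$ and for $t\to-\infty$,
\begin{equation}\label{eq:rates}
\|U-W\|_{L^1(te_0+\cC_L)}=O(|t|^{-1/2}),\qquad\|U-U(\cdot-he_0)\|_{L^1(te_0+\cC_L)}=O(|t|^{-3/2}).
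\end{equation}

All tubes have the same limit. Indeed, let $Q'$ be the limit of another tube. If the two axes are parallel, then \eqref{eq:rates} gives $Q'=Q$. Otherwise the axis of $Q'$ meets the backward cone from the center of $g_s$ at distance comparable to $|s|$. Near the meeting point, $U-Q'$ and the soliton of $g_s$ both tend to zero. By \eqref{eq:N},
\[\int_{\cC_1}\cR N_s=\int N_s\,\cA\one_{\cC_1}\gtrsim|s|^{-1},\]
which contradicts \eqref{eq:dec}.

By Lemma \ref{le:tube}, every point with $t\le0$ and $c_U(p)\ge\eta$ therefore lies at bounded distance from the axis of $Q$ and has scale comparable to that of $Q$. If there is no tube, there is no such point.

\medskip\noindent\textbf{Step 3.} By Lemma \ref{le:bdd}, $U$ is bounded on $\{t<0\}$. If there is no tube, Lemma \ref{le:sob} and \eqref{eq:hardy} give $\cR(U^4)\le1/2$ there. Then $U=\cR(U^5)$ forces $U=0$ on $\{t<0\}$.

So assume that tubes exist, and pass to the frame where $Q=W$. The half-space $\{t<0\}$ becomes $\Omega=\{t<-\ell\cdot x\}$, which contains the backward cone of each of its points. The norms of the traces change by bounded factors.

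By Step 2 and Lemma \ref{le:sob}, for large $L$ the traces of $U\one_{|x|>L}$ on these cones have $L^6$-norm $O(\eta^{1/3})$. We use \eqref{eq:hardy} and the inequality
\[\frac1{|x-y||y|}\le\frac1{|x|}\Big(\frac1{|x-y|}+\frac1{|y|}\Big).\]
They show that $\phi\mapsto\cR(U^4\one_{|x|>L}\phi)$ has norm at most $1/2$ on $L^\infty(\Omega)$ and on $|x|^{-1}L^\infty(\Omega)$. Since $\cR(U^5\one_{|x|\le L})=O(\jb{x}^{-1})$, the Neumann series gives $U=O(\jb{x}^{-1})$ on $\Omega$.

\medskip\noindent\textbf{Step 4.} Take $t_0<0$ with $|t_0|$ large. On $\{t<t_0\}$, let $\tilde U$ be the solution of
\[\tilde U=\cR\big(U^5\one_\Omega+\tilde U^5\one_{\Omega^c}\big)\]
obtained by monotone iteration from zero. The function $U$ is a supersolution by \eqref{eq:pos}. So is a suitable multiple of $\jb{x}^{-1}$, because $|x|\ge|t_0|$ on $\Omega^c\cap\{t<t_0\}$. Hence $\tilde U$ exists, and on $\{t<t_0\}$ it satisfies
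\[\tilde U=\cR(\tilde U^5),\qquad\tilde U\le U,\qquad\tilde U=O(\jb{x}^{-1}),\qquad\tilde U=U\text{ in }\Omega .\]

Let $\phi$ be $\tilde U-W$ or $\tilde U-\tilde U(\cdot-he_0)$. It is bounded, and $|\phi|\le C\cR(V|\phi|)$. The operator $\cG^L$ has norm $O(L^{-2})$ on $L^\infty$. Iterating the inequality once and using Lemma \ref{le:G}(2), we get, for $L$ large,
\[\sup_{t'\le t}\|\phi(t')\|_{L^\infty}\le C\sup_{t'\le t}\|\phi\|_{L^1((t'-1,t')\times B_L)}.\]
By \eqref{eq:rates}, the function $F=\tilde U^5-W^5$ therefore satisfies
\[|F(t)|\le C|t|^{-1/2}V,\qquad|F(t)-F(t-h)|\le C|t|^{-3/2}V\quad(0\le h\le1).\]
Let $F_1(t)=\int_0^1F(t-h)\,dh$. Then $F-F_1\in L^1_tL^2$ and $\pa_tF_1\in L^1_t\dot H^{-1}$, and $F_1(t)\to0$ in $\dot H^{-1}$ as $t\to-\infty$. An integration by parts in time gives
\[\tilde U-W=\cR F=\cR(F-F_1)+(-\Delta)^{-1}\Big(F_1(t)-\int_{-\infty}^t\cos\big((t-t')|\nabla|\big)\pa_tF_1(t')\,dt'\Big).\]
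So $(\tilde U,\pa_t\tilde U)\to(W,0)$ in $\cH$ as $t\to-\infty$. Also $\tilde U\in L^5_{\rm loc}L^{10}$. By Theorem \ref{thm:B}, $\tilde U$ is $W$ or a time translate of $W^\pm$.

\medskip\noindent\textbf{Step 5.} Let $y(t)=\int(U-W)Y\,dx$, for $t\in\R$. Its integrals over unit intervals are bounded, and $y''\ge k^2y$ in distributions by \eqref{eq:N}. If a mollification of $y$ were positive somewhere, it would grow exponentially in one direction. Hence $y\le0$. Since $\tilde U\le U$, this excludes $W^+$.

Thus $U=W^\tau$ on $\Omega\cap\{t<t_0\}$ for some $\tau\in[-\infty,\infty)$. As $U$ is bounded on $\Omega$, uniqueness in backward cones extends the equality to $\Omega$. Finally, in the original frame $\|\vec Q\|_\cH\le E_0$ by weak lower semicontinuity, so $|\ell|\le\ell_0$.
\end{proof}

\begin{proof}[Completion of the proof of Proposition \ref{pr:H}]
It suffices to treat small $\delta$. Let $\bar\mu_n=(T_+-t_n)/\delta\in(0,\infty]$ and
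\[\beta_n(t)=\sup\big\{d(u_{(t,x,\mu)},\cK):x\in\R^3,\ \mu\le\bar\mu_n\big\}.\]
For $t$ in a compact subset of $[0,T_+)$, we have $u_p\to0$ as $(x,\mu)$ leaves compact sets. So $\beta_n$ is continuous, and the supremum is attained when it is positive.

Any sequence of points with time at least $t_n$ and scale at most $\bar\mu_n$ leaves every compact set. By Lemma \ref{le:good}, for large $n$ we have $d(u_p,\cK_{\rm sol})\le\delta/2$ whenever $t_n\le t\le t_n+\mu/\delta$ and $\mu\le\bar\mu_n$.

Suppose that the proposition fails. Then for all large $n$ there is a first time $s_n\in(t_n,T_+)$ with $\beta_n(s_n)=\delta$. Let $p_n=(s_n,x_n,\mu_n)$ attain the supremum, and let $U$ be a blow-up limit along $p_n$. Then $d(U,\cK)=\delta$, and $(s_n-t_n)/\mu_n\to\infty$ by Lemma \ref{le:good}. The solution $u$ satisfies $(H_\delta)$ on $[t_n,s_n]$, so $\Fl(u;[t_n,s_n])\le M$ by Lemma \ref{le:flux}. Both properties pass to $U$ on $(-\infty,0]$.

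By \eqref{eq:res}, for $t_n\le t\le s_n$ we have
\[u=v_L+\sum_j\cR(Q_{jn}^5\one_{t<t_n})+\cR(u^5\one_{t>t_n})+o(1),\]
where the error is a free wave with vanishing energy. Rescale at $p_n$. The term $v_L$ disappears in the limit. So does the sum, which is $O((t-t_n)^{-1/2})$ by \eqref{eq:hardy}. In the last potential, the sources at distance more than $L\mu_n$ contribute $O(M^5L^{-1/2})$ after rescaling, again by \eqref{eq:hardy}. Hence $U=\cR(U^5)$ for $t<0$.

Lemma \ref{le:rig} now gives $d(U,\cK)=0$, a contradiction.
\end{proof}

\section{Proofs of the main results}\label{se:5}
Both theorems follow from the next statement.

\begin{prop}\label{pr:nc}
We have $\sup\{c_u(t,x,\mu):0\le t<T_+,\ x\in\R^3\}\to0$ as $\mu\to0$.
\end{prop}
\begin{proof}
Let $\eta$ be small. Choose $\gamma,\theta,\delta$ as in Section \ref{se:4}, and $a$ as in Proposition \ref{pr:H}. On $[0,a]$ the claim follows from the continuity of $\vec u$. For the same reason, all tube points with $t=a$ have scale at least some $\mu_a>0$.

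Fix $b\in(a,T_+)$. We apply Lemmas \ref{le:flux} and \ref{le:shadow}, and then Proposition \ref{pr:scale}(1) with $h_0=u_L$. They give a constant $K>1$ with the following property: along a piece of tube without satellites, the final scale is larger than $1/K$ times the initial one. The constant $K$ does not depend on $b$ or on the small parameters, so we may assume that $2K\theta<1$.

Let $\mu_*>0$ be the infimum of the scales of all tube points in $[a,b]$. We claim that $\mu_*\ge\mu_a/(2K)$. If not, take a tube point with scale at most $2\mu_*$ and follow its tube backward. At time $a$ the scale exceeds $2K\mu_*$, so there is a first moment at which it equals $2K\mu_*$. A satellite of a point on this piece would have scale at most $2K\theta\mu_*<\mu_*$, so there is none. But forward in time, the scale on this piece decreases by a factor of at least $K$. This contradiction proves the claim.

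The lower bound does not depend on $b$. By Lemma \ref{le:tube}, $c_u(t,x,\mu)<\eta$ for all $t\in[a,T_+)$ and all $x$, once $\mu$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Suppose that $T_+<\infty$. By Theorem \ref{thm:A} and Lemma \ref{le:good}, the blow-up limit along $(t_n,x_{1n},\lambda_{1n})$ is a soliton, and $\lambda_{1n}\to0$. This contradicts Proposition \ref{pr:nc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Given $\eta$, choose $\mu_0$ so that $c_u<\eta$ at all scales up to $\mu_0$. Lemma \ref{le:sob}, applied to constant graphs, gives
\[\int_{B_r(x)}u(t)^6\le C\eta^2+C(r/\mu_0)^3.\]
This proves the first assertion. Next, $\Fl(u;[0,\infty))<\infty$ by Lemma \ref{le:en} on $[0,a]$ and Lemma \ref{le:flux} on $[a,\infty)$. So the second assertion follows from Lemma \ref{le:bdd}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
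It suffices to check that $u_L\ge0$ for $t\ge0$. In the first case,
\[u_L(t,x)=\int_{|y|>t}\frac{-\Delta u_0(x+y)}{4\pi|y|}\,dy+\frac t{4\pi}\int_{\mathbb S^2}u_1(x+t\omega)\,d\omega .\]
In the second case, use Kirchhoff's formula
\[u_L(t,x)=\frac1{4\pi}\int_{\mathbb S^2}(u_0+t\omega\cdot\nabla u_0+tu_1)(x+t\omega)\,d\omega .\qedhere\]
\end{proof}

\appendix
\section{Some useful estimates}\label{ap:A}
\begin{lemma}\label{le:G}
\textup{(1)} The operator $\cG$ is bounded for $\|\cdot\|_w$, and $\|\cG^L\psi\|_w\lesssim L^{-1/2}\|\psi\|_w$.

\smallskip\noindent\textup{(2)} The operator $\cG_L^2$ has a bounded kernel. For fixed $P$, this kernel is supported in $J\times B_L$, where $J$ is an interval of length $O(L)$ in the past of $P$. If $\psi_n\rightharpoonup0$ as Radon measures, then $\cG_L^2\psi_n\to0$ in $L^1_{\rm loc}$.
\end{lemma}
\begin{proof}
(1) By Minkowski's inequality, $\|\cG^L\psi\|_{L^1(P+\cC_1)}$ is at most $C\|\psi\|_w$ times
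\[\int_{|y|\ge L/2-1}\frac{(1+|t|+|x|)^{5/2}+|y|^{5/2}}{\jb{y}^5|x-y|}\,dy\lesssim L^{-2}w(P)+L^{-1/2}.\]
Since $w\ge1$, the bound follows. The same computation applies to $\cG$.

(2) Use the coordinates $|x-y|$, $|y-x'|$ and the angle about the line through $x$ and $x'$. They give
\[\int\boldsymbol\delta\big(s-|x-y|-|y-x'|\big)\frac{dy}{|x-y||y-x'|}=2\pi\one_{s>|x-x'|},\]
where $\boldsymbol\delta$ is the Dirac mass. So the kernel equals $\frac1{8\pi}(\chi_LV)(x')\one_{t-t'>|x-x'|}$ times an average of $\chi_LV$ over an ellipsoid. It is bounded, has the stated support, and is continuous off the light cone. Hence it is a continuous function of $P'$ with values in $L^1_{\rm loc}(dP)$. This implies the last assertion.
\end{proof}

\begin{lemma}\label{le:pot}
Let $L\ge1$ and $\Psi=h+\cR\nu$, where $\nu\ge0$ and $h\ge0$ is a free wave in $\cC_{6L}$. If $F\ge0$ is supported in $\cC_L$, then
\[\int F\Psi\le C_L\|F\|_*\int_{O}\Psi,\qquad O=(-5L,5L)\times B_1 .\]
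\end{lemma}
\begin{proof}
We may assume that $h$ is smooth. The mean of $h(0,\cdot)$ over $\pa B_r(x)$ equals $\frac1{2r}\int_{-r}^rh(s,x)\,ds$. Using this for $x\in B_1$ and $r\le4L$, we get $\int_{B_{3L}}h(0,\cdot)\le C_L\int_Oh$. Using it again for $x\in B_L$ and $L\le r\le2L$, we get $\|h\|_{L^\infty_xL^1_t(\cC_L)}\le C_L\int_Oh$. This handles the term $h$.

For the other term, it suffices to show that $\cA F\le C_L\|F\|_*\cA\one_O$. We have $\cA F(t',x')\le C_L\|F\|_*\jb{x'}^{-1}$. If $\cA F(t',x')\neq0$, the forward cone from $(t',x')$ meets $\cC_L$. Its part over $B_1$ then lies in $O$, so $\cA\one_O(t',x')\gtrsim\jb{x'}^{-1}$.
\end{proof}

\begin{lemma}\label{le:en}
Let $[a,b]\subset[0,T_+)$. Then $\Fl(u;[a,b])<\infty$, and the trace $f$ of $u$ on any graph in $[a,b]$ satisfies
\begin{equation}\label{eq:en}
\frac12\int|\nabla f|^2\le E(u)+\frac16\int f^6 .
\end{equation}
\end{lemma}
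\begin{proof}
The density of the linear energy on a graph $\vt$ is $\frac12|\nabla f|^2+\frac12(1-|\nabla\vt|^2)u_t^2$. Since $\Box u\in L^1([a,b];L^2)$, approximation by smooth solutions of the inhomogeneous linear equation gives
\[\frac12\int|\nabla f|^2\le\frac12\|\vec u(a)\|_\cH^2+\int_{a<t<\vt(x)}u^5u_t .\]
The right side is bounded independently of $\vt$, and it equals the right side of \eqref{eq:en}.
\end{proof}

In the last two lemmas, $v$ is a function on $\R^{1+3}$ with $\|\vec v\|_{L^\infty\cH}\lesssim1$. Volumes refer to the measure $\mu^{-4}dx\,d\mu$.

\begin{lemma}\label{le:sob}
Let $f\in\dot H^1$ be the trace of $v$ on a graph $\vt$ in $I$. Let $E\subset\R^3$, $0<\eta\le1$ and $0<\mu_0\le\infty$. Let $\cB$ be the set of $(x,\mu)$, with $x\in E$ and $\mu\le\mu_0$, such that $c_v(t,x,\mu)\ge\eta$ for some $t\in I$ with $|t-\vt(x)|\le\mu$. Then
\[\int_E\big(f^6-C\eta^3\mu_0^{-3}\big)_+\le C\eta^2\|\nabla f\|_2^2+C\operatorname{Vol}(\cB).\]
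\end{lemma}
\begin{proof}
Let $f_\mu(x)$ be the mean of $f$ over $B_{\mu/3}(x)$, and let $t$ be the maximum of $\vt$ on the closure of this ball. Integrate $\pa_t(v^2)$ over a layer of thickness $\mu/3$ below the graph. With $p=(t,x,\mu)$, this gives
\begin{equation}\label{eq:trace}
\mu^{-2}\int_{B_{\mu/3}(x)}f^2\lesssim c_v(p)^2+c_v(p).
\end{equation}
Let $\alpha(\mu)=C(\eta/\mu)^{1/2}$ with $C$ large. Then $|f_\mu(x)|\le\alpha(\mu)/2$ for $x\in E$ and $\mu\le\mu_0$, unless $(x,\mu)\in\cB$. Therefore
\[\big|E\cap\{|f|>\alpha\}\big|\le4\alpha^{-2}\|f-f_\mu\|_2^2+\big|\{x:(x,\mu)\in\cB\}\big| .\]
Integrate against $6\alpha^5d\alpha$ over $\alpha\ge\alpha(\mu_0)$. By Plancherel's theorem, $\int_0^\infty\mu^{-3}\|f-f_\mu\|_2^2\,d\mu=C\|\nabla f\|_2^2$, and the claim follows.
\end{proof}

By the inequalities of H\"older and Hardy, for all $x\in\R^3$ and $r>0$,
\begin{equation}\label{eq:hardy}
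\int_E\frac{f(y)^4}{|x-y|}dy\le2\|f\|_{L^6(E)}^3\|\nabla f\|_2,\qquad\int_{|x-y|>r}\frac{|f(y)|^5}{|x-y|}dy\lesssim\|f\|_6^5\,r^{-1/2}.
\end{equation}

\begin{lemma}\label{le:bdd}
Let $\Fl(v;I)\le M$, and let $0\le v\le C+\cR(v^5\one_{t\in I})$ on $I\times\R^3$. Suppose that $c_v(p)<\eta$ whenever $t\in I$ and $\mu\le\mu_0$, where $\eta$ is small in terms of $M$. Then $v$ is bounded on $I\times\R^3$.
\end{lemma}
\begin{proof}
Let $\cR_r$ and $\cA_r$ be the potentials with the integration restricted to $|x-y|\le r$, and let $q=v^4\one_{t\in I}$. By Lemma \ref{le:sob} and \eqref{eq:hardy}, we have $\cR_rq\le1/4$ and $\cA_rq\le1/4$ for small $r$. So the operator $\phi\mapsto\cR_r(q\phi)$ has norm at most $1/2$ on $L^\infty$ and on $L^1(qe^{-|P|}dP)$. The function $v$ belongs to the second space. By \eqref{eq:hardy}, it satisfies $v\le C'+\cR_r(qv)$ with $C'=C+CM^5r^{-1/2}$. Iterating this inequality gives $v\le2C'$.
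\end{proof}

\section{A Liouville theorem for the linearized equation}\label{ap:B}
We use a classical fact \cite{Ag}. For real $\xi\ne0$, the equation
\begin{equation}\label{eq:LS}
f(x)=\int\frac{e^{-i\xi|x-y|}}{4\pi|x-y|}V(y)f(y)\,dy
\end{equation}
has no nonzero solution with $f=O(\jb{x}^{-1})$.

\begin{lemma}\label{le:liou}
Let $\psi$ be a smooth function with $\psi=\cG\psi$ and $\big\|\overline{|\psi|}\big\|_w<\infty$. Then $\psi\in\cT$.
\end{lemma}
\begin{proof}
\textbf{Step 1.} The operator $\cG^{r_0}$ commutes with spherical means, so $(\cG^{r_0})^j|\psi|\to0$ in $L^1_{\rm loc}$. Hence $\psi=\sum_{j\ge0}(\cG^{r_0})^j\cG_{r_0}\psi$, and
\begin{equation}\label{eq:n}
\|\psi\|_w\lesssim\sup_t\jb{t}^{-5/2}n_\psi(t)<\infty,\qquad n_\psi(t):=\|\psi\|_{L^1((t-1,t+1)\times B_{r_0})}.
\end{equation}

\medskip\noindent\textbf{Step 2.} Suppose that the Fourier transform of $\psi$ in $t$ has a frequency $\xi\ne0$ in its support. Convolve $\psi$ in $t$ with Schwartz functions whose Fourier transforms are supported within $1/j$ of $\xi$. This produces nonzero complex solutions $\psi_j=\cG\psi_j$, to which \eqref{eq:n} applies.

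Translate $\psi_j$ to a time where $\jb{t}^{-5/2}n_{\psi_j}(t)$ is at least half of its supremum, and normalize. Then $n_{\psi_j}(0)=1$ and $n_{\psi_j}(t)\lesssim\jb{t}^{5/2}$, so $\|\psi_j\|_w\lesssim1$. The time derivatives obey the same bound, because the frequencies are bounded.

By elliptic regularity and Lemma \ref{le:G}(1), a subsequence converges locally smoothly to a nonzero solution whose only frequency is $\xi$. It has the form $e^{i\xi t}(f_0+tf_1+t^2f_2)$, and the $w$-bound gives $f_m=O(\jb{x}^{3/2-m})$. The highest nonzero coefficient solves \eqref{eq:LS}. Iterating \eqref{eq:LS} shows that this coefficient is $O(\jb{x}^{-1})$, which is impossible.

\medskip\noindent\textbf{Step 3.} Hence $\psi=f_0+tf_1+t^2f_2$ with $f_m=O(\jb{x}^{3/2-m})$. Let $G=(-\Delta)^{-1}$. Comparing powers of $t$ in $\psi=\cG\psi$ gives
\begin{gather*}
f_2=G(Vf_2),\qquad f_1=G(Vf_1)-\frac1{2\pi}\int Vf_2,\\
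f_0=G(Vf_0)-\frac1{4\pi}\int Vf_1+\frac1{4\pi}\int|x-y|(Vf_2)(y)\,dy .
\end{gather*}
By the first equation, $f_2\in\operatorname{span}\{Z,\pa_iW\}$. Pair the second equation with $VZ$. Since $\int VZ\ne0$, we get $\int Vf_2=0$. So $f_2\in\operatorname{span}\{\pa_iW\}\subset L^2$, and $f_1\in\operatorname{span}\{Z,\pa_iW\}$.

Pairing the third equation with $Vf_2=-\Delta f_2$ gives
\[0=\iint|x-y|(Vf_2)(x)(Vf_2)(y)\,dx\,dy=-8\pi\|f_2\|_2^2,\]
so $f_2=0$. Pairing it with $VZ$ then gives $\int Vf_1=0$. Thus $f_1\in\operatorname{span}\{\pa_iW\}$ and $f_0\in\operatorname{span}\{Z,\pa_iW\}$, which means that $\psi\in\cT$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ag} S. Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa \textbf{2} (1975).
\bibitem{BC} A. Bahri and J.-M. Coron, \emph{On a nonlinear elliptic equation involving the critical Sobolev exponent: the effect of the topology of the domain}, Comm. Pure Appl. Math. \textbf{41} (1988).
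\bibitem{BG} M. Beceanu and M. Goldberg, \emph{Strichartz estimates and maximal operators for the wave equation in $\R^3$}, J. Funct. Anal. \textbf{266} (2014).
\bibitem{BS} M. Beceanu and A. Soffer, \emph{A positivity criterion for the wave equation and global existence of large solutions}, arXiv preprint (2016).
\bibitem{BE} G. Bianchi and H. Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. \textbf{100} (1991).
\bibitem{CGS} L. Caffarelli, B. Gidas and J. Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. \textbf{42} (1989).
\bibitem{CK} H. Chen and S. Kim, \emph{Sharp quantitative stability of the Yamabe problem}, arXiv preprint (2024).
\bibitem{CHS} X. Chen, J. Holmer and S. Shen, \emph{Conformal oscillation, a global Kelvin tower, and concentric Type II blow-up for the three-dimensional quintic wave equation}, arXiv:2611.41699.
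\bibitem{dPMW} M. del Pino, M. Musso and J. Wei, \emph{Infinite-time blow-up for the 3-dimensional energy-critical heat equation}, Anal. PDE \textbf{13} (2020).
\bibitem{DSW} B. Deng, L. Sun and J. Wei, \emph{Sharp quantitative estimates of Struwe's decomposition}, Duke Math. J. \textbf{174} (2025).
\bibitem{DHKS} R. Donninger, M. Huang, J. Krieger and W. Schlag, \emph{Exotic blowup solutions for the $u^5$ focusing wave equation in $\R^3$}, Michigan Math. J. \textbf{63} (2014).
\bibitem{DK} R. Donninger and J. Krieger, \emph{Nonscattering solutions and blowup at infinity for the critical wave equation}, Math. Ann. \textbf{357} (2013).
\bibitem{DJKM} T. Duyckaerts, H. Jia, C. Kenig and F. Merle, \emph{Soliton resolution along a sequence of times for the focusing energy critical wave equation}, Geom. Funct. Anal. \textbf{27} (2017); arXiv:1601.01871.
\bibitem{DKM1} T. Duyckaerts, C. Kenig and F. Merle, \emph{Universality of blow-up profile for small radial type II blow-up solutions of the energy-critical wave equation}, J. Eur. Math. Soc. \textbf{13} (2011).
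\bibitem{DKM2} T. Duyckaerts, C. Kenig and F. Merle, \emph{Profiles of bounded radial solutions of the focusing, energy-critical wave equation}, Geom. Funct. Anal. \textbf{22} (2012).
\bibitem{DKM3} T. Duyckaerts, C. Kenig and F. Merle, \emph{Classification of radial solutions of the focusing, energy-critical wave equation}, Camb. J. Math. \textbf{1} (2013).
\bibitem{DM} T. Duyckaerts and F. Merle, \emph{Dynamics of threshold solutions for energy-critical wave equation}, Int. Math. Res. Pap. (2008); arXiv:0710.5934.
\bibitem{G} M. Grillakis, \emph{Regularity and asymptotic behavior of the wave equation with a critical nonlinearity}, Ann. of Math. \textbf{132} (1990).
\bibitem{J} J. Jendrej, \emph{Bounds on the speed of type II blow-up for the energy critical wave equation in the radial case}, Int. Math. Res. Not. (2016).
\bibitem{JL} J. Jendrej and A. Lawrie, \emph{Soliton resolution for the energy-critical nonlinear wave equation in the radial case}, Ann. PDE \textbf{9} (2023).
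\bibitem{Jo} K. J\"orgens, \emph{Das Anfangswertproblem im Gro\ss en f\"ur eine Klasse nichtlinearer Wellengleichungen}, Math. Z. \textbf{77} (1961).
\bibitem{Ka} S. Kaplan, \emph{On the growth of solutions of quasi-linear parabolic equations}, Comm. Pure Appl. Math. \textbf{16} (1963).
\bibitem{KM} C. Kenig and F. Merle, \emph{Global well-posedness, scattering and blow-up for the energy-critical focusing non-linear wave equation}, Acta Math. \textbf{201} (2008).
\bibitem{KNS} J. Krieger, K. Nakanishi and W. Schlag, \emph{Global dynamics of the nonradial energy-critical wave equation above the ground state energy}, Discrete Contin. Dyn. Syst. \textbf{33} (2013); arXiv:1112.5663.
\bibitem{KS1} J. Krieger and W. Schlag, \emph{On the focusing critical semi-linear wave equation}, Amer. J. Math. \textbf{129} (2007).
\bibitem{KS2} J. Krieger and W. Schlag, \emph{Full range of blow up exponents for the quintic wave equation in three dimensions}, J. Math. Pures Appl. \textbf{101} (2014).
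\bibitem{KST} J. Krieger, W. Schlag and D. Tataru, \emph{Slow blow-up solutions for the $H^1(\R^3)$ critical focusing semilinear wave equation}, Duke Math. J. \textbf{147} (2009).
\bibitem{L} M. Ledoux, \emph{On improved Sobolev embedding theorems}, Math. Res. Lett. \textbf{10} (2003).
\bibitem{MM} H. Matano and F. Merle, \emph{On nonexistence of type II blowup for a supercritical nonlinear heat equation}, Comm. Pure Appl. Math. \textbf{57} (2004).
\bibitem{WW} K. Wang and J. Wei, \emph{Refined blowup analysis and nonexistence of Type II blowups for an energy critical nonlinear heat equation}, arXiv:2101.07186.
\end{thebibliography}
\end{document}
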